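# Solitary and periodic gravity waves of arbitrary shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional pure-gravity water wave problem with vorticity has solitary waves with no axis of symmetry. More generally, every smooth embedded curve that is flat at infinity and does not dip below its asymptotic level is a $C^1$ limit of free surfaces of solitary waves. Every smooth embedded periodic curve is a $C^1$ limit of free surfaces of periodic waves. The waves are real analytic and have a single, entire vorticity function. The same proof shows that every smooth bounded planar domain is a $C^1$ limit of domains on which a semilinear Serrin problem has a sign-changing solution.

## 1. Introduction

Consider a fluid region $\Omega$ between the bed $\{y=0\}$ and a free surface $\mathcal S$. In the moving frame, the stream function of a travelling gravity wave solves

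$$
\begin{cases}
-\Delta\psi=\gamma(\psi)&\text{in }\Omega,\\
\psi=\text{const}&\text{on }y=0,\\
\psi=0,\quad |\nabla\psi|^2+2gy=Q&\text{on }\mathcal S .
\end{cases}\tag{1.1}
$$

Must a solitary wave be symmetric? More generally, which shapes can $\mathcal S$ take?

### Previous results

If $\psi_y$ is bounded away from zero, every nontrivial solitary wave is supercritical, symmetric, and monotone on each side of a single crest. This classification is due to Craig–Sternberg [CS], Hur [H] and Kozlov–Lokharu–Wheeler [KLW], among others.

Solitary waves beyond this hypothesis were constructed in [KKL, HaW, CVWW]. Dávila, del Pino, Musso and Wheeler [DDMW] obtained overhanging ones, close to a disc joined to a strip, for small $g$. All these waves are symmetric, as are the overhanging periodic waves of [HuW, CH].

Kozlov and Lokharu [KL] found small non-symmetric steady waves, without showing them to be periodic or solitary. Wang, Yan and Zhou [WYZ] recently constructed asymmetric *periodic* waves. Their surfaces are nearly flat, and the flow contains three vortices, each with its own vorticity function. They discuss the solitary case in an appendix, but their main theorem is periodic.

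To my knowledge, no asymmetric solitary gravity wave has been constructed, and no result allows the shape of a wave to be prescribed.

### New results

Call a smooth, properly embedded copy $\Sigma\subset\{y>0\}$ of $\mathbb R$ *admissible* if one of the following holds:

* **(S)** for some $d>0$, it lies in $\{y\ge d\}$ and coincides with the line $y=d$ outside a compact set;
* **(P)** it is invariant under a nonzero horizontal translation.

The curve need not be a graph. A curve $\mathcal S$ is *$\varepsilon$-close* to $\Sigma$ if there is a diffeomorphism $\Theta:\Sigma\to\mathcal S$ with $\|\Theta-\mathrm{id}\|_{C^1(\Sigma)}<\varepsilon$.

**Theorem 1.** *Let $\Sigma$ be admissible, $g\ge0$, $Q>2g\max_\Sigma y$ and $\varepsilon>0$. There is a vorticity function*

$$\gamma(\psi)=-\lambda^2\psi+\sum_{j=1}^N C_je^{B_j\psi}\tag{1.2}$$

*for which (1.1) has a real-analytic solution whose free surface is real analytic and $\varepsilon$-close to $\Sigma$.*

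*In case (P), the solution has the period of $\Sigma$. In case (S), it is a solitary wave: it converges to the same shear flow $\psi_\infty(y)$ as $x\to\pm\infty$. This shear flow has no stagnation and is supercritical, that is, $g\int(\psi_\infty')^{-2}dy<1$.*

The condition on $Q$ says only that $\Sigma$ lies below the stagnation height allowed by Bernoulli's law.

**Corollary 2.** *For every $g>0$ there are real-analytic solitary gravity waves whose surfaces have no vertical axis of symmetry. They can have arbitrarily many crests, can overhang, and can have an arbitrarily large ratio of amplitude to depth.*

*Proof.* Choose $\Sigma$ of type (S) with these features. Suppose that surfaces converging to $\Sigma$ had axes $x=x_n$. The $x_n$ would be bounded, because $\Sigma$ is not flat but is flat outside a compact set. A limit point would give an axis of $\Sigma$. The other features persist under $C^1$-small perturbations. ∎

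**Theorem 3.** *Let $\Omega_0\subset\mathbb R^2$ be a bounded connected smooth domain of any topology, and let $\varepsilon>0$. There are a domain $\Omega$ with analytic boundary $\varepsilon$-close to $\partial\Omega_0$, a function $\gamma$ of the form (1.2), and a solution of*

$$-\Delta\psi=\gamma(\psi)\ \text{ in }\Omega,\qquad \psi=0,\quad\partial_n\psi=-1\ \text{ on }\partial\Omega .$$

For positive $\psi$, Serrin's theorem [S] forces $\Omega$ to be a disc. Ruiz [R] found sign-changing solutions on perturbations of a ball. Theorem 3 shows that such domains are dense.

**Scope.** The function $\gamma$ depends on the target and on $\varepsilon$, and the interior velocities are very large. Nothing is claimed for irrotational flow or for a prescribed $\gamma$. Solitary targets that dip below their asymptotic level are not covered.

### Method and credits

The aim of breaking rigidity by allowing stagnation comes from the paper of Hsiao, Liang, To and Zhang [HLTZ] on pure capillary waves. They overcome a rigidity theorem by using a background shear to remove the real roots of the dispersion relation. They work in flattened Euler variables, which tolerate stagnation. (A background shear also makes the surface operator invertible in [WYZ].)

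A similar role is played here by the shear $\psi=q\lambda^{-1}\sinh\lambda(d-y)$. Its dispersion function

$$q^2\sqrt{k^2+\lambda^2}\,\coth\big(d\sqrt{k^2+\lambda^2}\big)-g$$

is strongly positive for large $\lambda$. The surface problem is then coercive along an arbitrary curve, and vortices interact through an exponentially decaying kernel. We build a rigid arch of vortices just below $\Sigma$. The surface follows the arch at an almost constant distance and exerts a negligible force on it.

Several other ideas are borrowed:

* Balanced networks of exponentially interacting spikes come from [AMPW].
* The use of variable disc radii, here amplitudes, to make contact conditions independent appears in [CGT].
* Exponentially localized vortices under nearly flat capillary–gravity waves appear in [EWZ, FWZ].
* Our vortex cores are Liouville bubbles, as in [BP, DKM].
* A reduction of the free boundary problem to a Robin problem for one unknown is used in [DDMW].

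## 2. Set-up

In case (P), put $d=\min_\Sigma y$. After a $C^1$-small periodic change near a lowest point, we may assume that $\Sigma\subset\{y\ge d\}$ contains a segment of the line $y=d$.

In both cases there is then a compact arc $\Sigma'\subset\Sigma$, with endpoints on this line, such that the rest of $\Sigma$ lies on the line. In case (P), the arc is shorter than one period, and "the rest" means the complement of its translates. In that case all functions below are periodic, and sums over vortices include their periodic copies.

Let $\nu$ be the unit normal of $\Sigma$ pointing out of the fluid. Let $r$ be the signed distance to $\Sigma$, positive in the air. Fix $\rho\in(0,d/4)$ so small that $\{|r|\le2\rho\}$ is a tubular neighbourhood on which $q=\sqrt{Q-2gy}$ has a positive lower bound. Extend $\nu$ as $\nabla r$, and set

$$\mathcal U=\{|r|\le\rho/2\},\qquad y_0=d-\rho,\qquad \sigma=\{P-\rho\nu(P):P\in\Sigma'\}.$$

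The arc $\sigma$ lies in $\{y\ge y_0\}$ and has its endpoints on $y=y_0$. In case (P), it has positive distance from its translates.

We choose a small mesh $h$, then a large $\lambda$, and finally a large $\tau$. In the variable $z=\lambda(x,y)$, with $q_\lambda(z)=q(z/\lambda)$, we shall solve

$$(1-\Delta)u=f(u),\qquad u=A\ \text{ on the bed},\qquad u=0,\ \ |\nabla u|=q_\lambda\ \text{ on the surface}.\tag{2.1}$$

Then $\psi(P)=\lambda^{-1}u(\lambda P)$ solves (1.1) with $\gamma(\psi)=-\lambda^2\psi+\lambda f(\lambda\psi)$.

We use the following facts about modified Bessel functions:

* $(1-\Delta)K_0(|z|)=2\pi\delta_0$ and $K_0'=-K_1$;
* $K_0(|z|)+\log|z|$ is $C^1$;
* $K_0(s)$ and $K_1(s)$ are both asymptotic to $\sqrt{\pi/(2s)}\,e^{-s}$ as $s\to\infty$.

The coordinate unit vectors are $\mathbf e_1,\mathbf e_2$.

## 3. A balanced arch

Let $P_0$ be an endpoint of $\sigma$. Consider the triangular lattice $P_0+h(m+ne^{i\pi/3})$, $m,n\in\mathbb Z$. Its row $n=0$ lies on $y=y_0$.

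Call a lattice point a *hub* if $m\equiv n\pmod 3$. The six neighbours of a hub are not hubs. They span a hexagon, and these hexagons tile the plane.

Select all hubs with $n\ge0$ whose closed hexagons meet $\sigma$. The *wheel* of a selected hub consists of the hub and its neighbours with $n\ge0$. A hub in row $0$, such as $P_0$, gives a *half wheel*. All other wheels are full.

Let $P_1,\dots,P_N$ be the points of all the wheels. Put $s_j=-1$ for hubs and $s_j=1$ otherwise. Every $P_j$ is within $2h$ of $\sigma$, and every point of $\sigma$ is within $h$ of some $P_j$.

There are two kinds of *bonds*. An *edge* is a pair $\{j,k\}$ with $|P_j-P_k|=h$; we write $e_{jk}=(P_k-P_j)/h$. An *anchor* is an index $j$ with $P_j$ in row $0$. For a real function $\omega$ on the bonds, put

$$(\mathcal B\omega)_j=\sum_k\omega_{jk}e_{jk}-\omega_j\mathbf e_2 ,$$

omitting absent bonds. The map $\mathcal B$ takes values in

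$$W=\Big\{F\in(\mathbb R^2)^N:\ \sum_jF_j\cdot\mathbf e_1=0\Big\}.$$

For $t=(\xi_j,\alpha_j)_{j\le N}\in(\mathbb R^2\times\mathbb R)^N$, define

$$(\mathcal At)_{jk}=\alpha_j+\alpha_k-e_{jk}\cdot(\xi_k-\xi_j),\qquad(\mathcal At)_j=\alpha_j-\mathbf e_2\cdot\xi_j,$$

$$\omega_{jk}(t)=s_js_ke^{(\mathcal At)_{jk}},\qquad\omega_j(t)=s_je^{(\mathcal At)_j},\qquad\mathcal F(t)=\mathcal B\omega(t).$$

**Proposition 4.** *There is $t^*$ such that $\mathcal F(t^*)=0$, the derivative $D\mathcal F(t^*)$ maps onto $W$, and the $\alpha_j^*$ are pairwise distinct.*

*Proof.* Call a bond *principal* if it is a spoke or rim edge of a wheel, or one of the three anchors of a half wheel.

*Step 1: the restriction of $\mathcal B$ to the principal bonds maps onto $W$.* Let $(v_j)$ be orthogonal to its range. Then $e_{jk}\cdot(v_j-v_k)=0$ on principal edges, and $\mathbf e_2\cdot v_j=0$ on principal anchors.

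On each triangle of a wheel, $v$ is therefore an infinitesimal rigid motion. Two such motions that agree at two points are equal, so $v$ is rigid on each wheel. The selected hexagons cover the connected set $\sigma$, and two wheels whose hexagons meet share two points. Hence $v$ is a single rigid motion. The anchors of the half wheel at $P_0$ force it to be a horizontal translation. Thus $v\in W^\perp$.

*Step 2: there is $\omega^*\in\ker\mathcal B$ with $s_js_k\omega^*_{jk}>0$ and $s_j\omega_j^*>0$ on every bond.* On a full wheel, put $1$ on the rim edges and $-1$ on the spokes. On a half wheel, put

* $1$ on the three rim edges;
* $-1$ on the two oblique spokes and $-\frac12$ on the two horizontal spokes;
* $\frac{\sqrt3}2$ on the two outer anchors and $-\sqrt3$ on the anchor of the hub.

Direct calculation shows that each of these functions lies in $\ker\mathcal B$. Their sum has the required strict sign on every principal bond. Give the remaining bonds small values of the required sign. By Step 1, a small correction on the principal bonds restores $\mathcal B\omega=0$.

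*Step 3: $\mathcal A$ is onto.* Order the points row by row from the bottom, and from left to right in each row. The edges from $P_j$ to earlier points, together with its anchor if present, number at most three. The corresponding components of $\mathcal At$ have the form

$$\alpha_j+e\cdot\xi_j+(\text{earlier variables}),$$

with distinct unit vectors $e$. Three distinct points of a circle are not collinear, so the vectors $(e,1)$ are linearly independent. We can therefore solve successively for each $(\xi_j,\alpha_j)$.

Choose $t^*$ with $\mathcal At^*=\log|\omega^*|$. Then $\mathcal F(t^*)=0$, and $D\mathcal F(t^*)=\mathcal B\operatorname{diag}(\omega^*)\mathcal A$ maps onto $W$.

*Step 4: distinct amplitudes.* Put $w_j=(P_j-P_0)/h+i/2\in\mathbb C$. The following two vectors lie in $\ker\mathcal A$:

$$(\xi_j,\alpha_j)=(w_j^2,\ \operatorname{Re}w_j),\qquad(\xi_j,\alpha_j)=\big(w_j^3+\tfrac12\bar w_j,\ \tfrac32\operatorname{Re}w_j^2\big).$$

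Indeed, in both cases

$$\operatorname{Re}\big[\bar e\,(\xi(w+e)-\xi(w))\big]=\alpha(w)+\alpha(w+e)\quad\text{for }|e|=1,$$

and $\operatorname{Im}\xi=\alpha$ when $\operatorname{Im}w=\frac12$. The functions $\operatorname{Re}w$ and $\operatorname{Re}w^2$ separate points of the upper half-plane. Adding a generic combination of these vectors to $t^*$ makes the $\alpha_j^*$ distinct. ∎

By the implicit function theorem, there are $r_0>0$ and a continuous map $v\mapsto t(v)$ on $\{v\in W:|v|\le r_0\}$ with

$$\mathcal F(t(v))=v,\qquad t(0)=t^*.\tag{3.1}$$

Let $\mathcal T$ be its compact image. Shrinking $r_0$, we arrange that on $\mathcal T$ the $\alpha_j$ are distinct and

$$|\xi_j-\xi_j^*|\le h,\qquad|\alpha_j-\alpha_j^*|\le h .$$

These objects depend on $h$ but not on $\lambda$.

## 4. The field of the arch

For $t\in\mathcal T$, set

$$p_j=\lambda P_j+\xi_j,\qquad a_j=s_je^{\lambda\rho+\alpha_j},\qquad A=e^{\lambda d}K_1(\lambda h),\qquad\Lambda=2\pi e^{2\lambda\rho}K_1(\lambda h),$$

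$$\Phi_t(z)=Ae^{-z_2}+\sum_ja_j\big[K_0(|z-p_j|)-K_0(|z-\bar p_j|)\big].\tag{4.1}$$

The bar denotes reflection in the bed. Then $\Phi_t=A$ on the bed, and above the bed

$$(1-\Delta)\Phi_t=\mu_t:=2\pi\sum_ja_j\delta_{p_j}.$$

Write $p_j^*$ and $\Phi$ for the objects at $t=t^*$. Define the force on the $j$th vortex by

$$\mathsf F_j[u]=-\oint_{\partial B_4(p_j^*)}\Big(\partial_nu\,\nabla u-\tfrac12\big(|\nabla u|^2+u^2\big)n\Big).$$

**Lemma 5.** *For fixed small $h$, we have $\mathsf F[\Phi_t]/\Lambda\to\mathcal F(t)$ as $\lambda\to\infty$, uniformly on $\mathcal T$.*

*Proof.* The integrand is the flux of a tensor that is divergence free where $\Delta u=u$. Shrinking the circle to $p_j$ gives

$$\mathsf F_j[\Phi_t]=2\pi a_j\nabla\big(\Phi_t-a_jK_0(|\cdot-p_j|)\big)(p_j).$$

A neighbour $P_k$ contributes

$$2\pi a_ja_kK_1(|p_k-p_j|)\frac{p_k-p_j}{|p_k-p_j|},\qquad |p_k-p_j|=\lambda h+e_{jk}\cdot(\xi_k-\xi_j)+O(\lambda^{-1}).$$

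After division by $\Lambda$, this tends to $\omega_{jk}(t)e_{jk}$.

If $P_j$ is in row $0$, the term $Ae^{-z_2}$ contributes exactly $-\Lambda\omega_j(t)\mathbf e_2$. In higher rows its contribution is exponentially smaller than $\Lambda$. All other vortices, images and periodic copies are at distance at least $\sqrt3\lambda h-O(1)$, so they are negligible. ∎

In the rest of this section and in Section 5, $C$ is independent of $h$ and $\lambda$. The symbol $o(1)$ denotes a quantity with $\lim_{h\to0}\limsup_{\lambda\to\infty}\sup|o(1)|=0$, where the supremum is over $t\in\mathcal T$ and all base points.

**Lemma 6.** *For small $h$, large $\lambda$ and $P\in\mathcal U$, we have $\Phi(\lambda P)>0$. For all fixed $k$ and $R$,*

$$\lambda^{-1}\log\Phi(\lambda P)=-r(P)+o(1),\qquad\frac{\Phi_t(\lambda P+\zeta)}{\Phi(\lambda P)}=e^{-\nu(P)\cdot\zeta}+o(1)\ \text{ in }C^k(|\zeta|\le R).$$

*Proof.* Let $P=(x,y)$, and abbreviate $r=r(P)$ and $\nu=\nu(P)$. Assign a *source* $Y$ to each term of (4.1). It is $P_j$ or $\bar P_j$ for a Bessel term, and $(x,y_0-h)$ for the first term.

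At $\lambda P+\zeta$, each term has modulus at most $C_{h,R}\,e^{\lambda(\rho-|P-Y|)}$. If $|P-Y|\le2\rho$, its modulus is also at least $c_{h,R}\,\lambda^{-1/2}e^{\lambda(\rho-|P-Y|)}$.

Let $m=\min_Y|P-Y|$. Call a term *leading* if $|P-Y|<m+h/2$. The sum of the moduli of the other terms is exponentially small relative to a term with $|P-Y|=m$.

*The value of $m$.* Every source is within $2h$ of the set of points below $\Sigma$ at distance at least $\rho$ from $\Sigma$. The point $P'=P+(\rho-r)\nu$ is above $\Sigma$ at distance $\rho$. Hence

$$|P'-Y|\ge2\rho-2h,\qquad m\ge\rho+r-2h .$$

The point $P-(\rho+r)\nu$ either lies on $\sigma$ (or a periodic copy), or equals $(x,y_0)$. In either case a source lies within $h$ of it. So $m\le\rho+r+h$.

*The direction of the leading terms.* For a leading source, these bounds give

$$|P'-Y|\ge|P'-P|+|P-Y|-4h .$$

Both lengths on the right lie between $\rho/4$ and $2\rho$. The law of cosines gives $(P-Y)/|P-Y|=\nu+O(\sqrt h)$.

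*The sign of the leading terms.* Images are not leading, since their distance from $P$ exceeds $3\rho$. Let $Y$ be a hub, and put $L=|P-Y|$. Since $y>y_0$, some rim point of its wheel lies in a direction from $Y$ within $30^\circ$ of $P-Y$. This holds for half wheels too. The squared distance from that point to $P$ is at most

$$L^2-\sqrt3Lh+h^2\le(L-h/2)^2 .$$

So hubs are not leading, and all leading terms are positive.

Positivity and the first formula follow. Passing from $(t^*,\lambda P)$ to $(t,\lambda P+\zeta)$ multiplies every leading term by $e^{-\nu\cdot\zeta}+o(1)$. This gives the second formula in $C^0$. Interior estimates for $\Delta\Phi_t=\Phi_t$ give it in $C^k$. ∎

### The reference domain

By Lemma 6, the function $\lambda^{-1}\log\big(2\Phi(\lambda P)/q(P)\big)$ equals $-r+o(1)$ in $C^1(\mathcal U)$. Hence

$$S=\{z\in\lambda\mathcal U:\Phi(z)=q_\lambda(z)/2\}$$

is a smooth curve, and $S/\lambda$ is a normal graph over $\Sigma$ of $C^1$ norm $o(1)$.

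Let $D$ be the region between the bed and $S$. On any ball of fixed radius about $z_0\in S$, the domain $D$ is $o(1)$-close in every $C^k$ to the half-plane $\{\nu\cdot(z-z_0)<0\}$, where $\nu=\nu(z_0/\lambda)$. The discs $B_4(p_j^*)$ lie in $D$, far from each other and from $\partial D$.

For a finite signed measure $\mu$ supported in $\bigcup_j\bar B_3(p_j^*)$, let $\Phi_\mu$ be $Ae^{-z_2}$ plus the Dirichlet potential of $\mu$ for $1-\Delta$ in the upper half-plane. Thus $\Phi_{\mu_t}=\Phi_t$.

Subtract from $\Phi_\mu$ the bounded solution of the homogeneous equation in $D$ that equals $\Phi_\mu$ on $S$ and vanishes on the bed. The result $U_\mu$ satisfies

$$(1-\Delta)U_\mu=\mu\ \text{ in }D,\qquad U_\mu=0\ \text{ on }S,\qquad U_\mu=A\ \text{ on the bed}.$$

Since $\Phi_t=q_\lambda/2+o(1)$ on $S$, the maximum principle and Schauder estimates give

$$\|U_{\mu_t}-\Phi_t\|_{C^1(\bar D)}\le C.\tag{4.2}$$

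Moreover, for $z_0\in S$ and fixed $k,R$,

$$U_{\mu_t}(z_0+\zeta)=-q_\lambda(z_0)\sinh(\nu\cdot\zeta)+o(1)\quad\text{in }C^k(\bar D\cap B_R(z_0)).\tag{4.3}$$

To see this, take any sequence of parameters and base points along which the errors in Lemma 6 tend to zero. Along a subsequence, $q_\lambda(z_0)\to q_0$ and the normals converge. By Schauder estimates, a further subsequence of the translates of $\Phi_t-U_{\mu_t}$ converges to a bounded solution in a half-plane with boundary value $q_0/2$. The only such solution is $\frac12q_0e^{\nu\cdot\zeta}$. Together with Lemma 6, this proves (4.3).

## 5. The free surface

Write $U=U_{\mu_{t^*}}$ and $\mathcal C=\{z\in\bar D:\operatorname{dist}(z,S)\le2\}$. Let $\chi$ be a fixed cutoff function of $\operatorname{dist}(z,S)$, equal to $1$ near $S$ and to $0$ at distance at least $1$. Put

$$X=-\chi\,\nabla U/|\nabla U|^2,$$

extended by zero outside $\mathcal C$. By (4.3), $X$ is bounded in every $C^k$.

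Let $\mathcal X$ be the space of $w\in C^{2,1/2}(\bar D)$ that vanish on the bed. For small $w$, define the flattening map and the unknown $u$ by

$$\Xi_w=\mathrm{id}+wX,\qquad u\circ\Xi_w=U_\mu+(1-\chi)w.\tag{5.1}$$

The field $wX$ extends across $S$ with small $C^1$ norm. Hence $\Xi_w$ is a diffeomorphism from $D$ onto the region between the bed and $\Xi_w(S)$. The function $u$ vanishes on $\Xi_w(S)$ and equals $A$ on the bed. Away from the collar $\mathcal C$, we simply have $u=U_\mu+w$.

Let $\chi_j$ be translates of a fixed cutoff, equal to $1$ on $B_1(p_j^*)$ and supported in $B_2(p_j^*)$. Put $\chi_0=1-\sum_j\chi_j$.

**Proposition 7.** *For every sufficiently small $\eta>0$ there is $\eta'>0$ such that the following holds for small $h$ and $\lambda\ge\lambda_0(h)$. Let $\mu$ be a bounded function supported in $\bigcup_j\bar B_3(p_j^*)$, and let $f$ be smooth. Put $M=\|U_\mu\|_{C^1(\operatorname{supp}\chi_0)}$, and suppose that*

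$$\|U_\mu-U\|_{C^3(\mathcal C)}\le\eta',\qquad(1+M)\|f\|_{C^2([-M-1,M+1])}\le\eta'.\tag{5.2}$$

*Then there is a unique $w\in\mathcal X$ with $\|w\|\le\eta$ such that*

$$(1-\Delta)u=\mu+\chi_0f(u)\ \text{ in }\Xi_w(D),\qquad|\nabla u|=q_\lambda\ \text{ on }\Xi_w(S).\tag{5.3}$$

*It depends continuously on $(\mu,f)\in L^\infty\times C^2_{\rm loc}$.*

*In case (S), the surface and $u$ converge, locally in $C^2$, to the same shear flow $u_\infty(z_2)$ at both ends. This flow satisfies $u_\infty'<0$ and $\int(u_\infty')^{-2}dz_2\le C$.*

*Proof.* Define

$$\mathcal G(w,\mu)=\left(\big[(1-\Delta)u-\mu\big]\circ\Xi_w,\ \ \frac{(|\nabla u|^2-q_\lambda^2)\circ\Xi_w}{2\partial_nU}\bigg|_S\right)\in C^{0,1/2}(\bar D)\times C^{1,1/2}(S).$$

Problem (5.3) becomes

$$\mathcal G(w,\mu)=\big(\chi_0f(U_\mu+(1-\chi)w),\,0\big).\tag{5.4}$$

Off $\mathcal C$, the first component of $\mathcal G$ is $(1-\Delta)w$. On $\mathcal C$, it is a smooth pointwise function of $w,U_\mu,X,\chi$ and their derivatives of order at most two. The second component involves only derivatives of order at most one, and $q_\lambda^2$ is affine. Hence $\mathcal G$ has uniformly bounded first and second derivatives in $w\in\mathcal X$ and $U_\mu|_{\mathcal C}\in C^3$ near $(0,U)$.

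At $(0,\mu_{t^*})$, the variation of $u$ in the direction $w$ is $(1-\chi)w-wX\cdot\nabla U=w$. Therefore

$$D_w\mathcal G(0,\mu_{t^*})w=\big((1-\Delta)w,\ \partial_nw+cw\big),\qquad c=\frac{X\cdot\nabla(|\nabla U|^2-q_\lambda^2)}{2\partial_nU}.$$

Since $\cosh^2$ has value $1$ and derivative $0$ at the origin, (4.3) gives $\|c\|_{C^{1,1/2}(S)}=o(1)$ and $\|\mathcal G(0,\mu_{t^*})\|=o(1)$.

The operator $\mathcal Lw=((1-\Delta)w,\partial_nw|_S)$ is invertible on $\mathcal X$, with $\|\mathcal L^{-1}\|\le C$. Indeed, for a large fixed $C_0$, the positive function

$$\bar w=C_0-\chi\operatorname{dist}(\cdot,S)$$

satisfies $(1-\Delta)\bar w\ge1$ and $\partial_n\bar w=1$ on $S$. This barrier and the Schauder theory [GT, Chapter 6] give existence and the bound. In case (S), the comparison principle for bounded functions follows by adding small multiples of the unbounded supersolution $\sqrt{1+z_1^2}+C\bar w$.

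Now consider the map

$$w\mapsto w-\mathcal L^{-1}\big[\mathcal G(w,\mu)-(\chi_0f(U_\mu+(1-\chi)w),0)\big].$$

On $\|w\|\le\eta$, its Lipschitz constant is at most $C(\eta+\eta')+o(1)$. Its value at $0$ has norm at most $C\eta'+o(1)$. For small $\eta$ and $\eta'\ll\eta$, it is a contraction of this ball. This proves existence, uniqueness and continuity.

In case (S), both $\Phi$ and $\Phi_\mu$ tend to $Ae^{-z_2}$ as $|z_1|\to\infty$. So $S$ tends to the line $z_2=d_\infty$ on which $Ae^{-z_2}=q_\lambda/2$. Both $U$ and $U_\mu$ tend to

$$U_\infty=A\sinh(d_\infty-z_2)/\sinh d_\infty .$$

Any sequence of translates of $w$ escaping to either end has a subsequence converging in $C^2_{\rm loc}$. The limit solves the version of (5.4) on the flat strip and has norm at most $\eta$. The same contraction estimates hold on the strip, so this solution is unique. By translation invariance it depends only on $z_2$. This proves convergence to the same flow at both ends.

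Finally, $-U_\infty'\ge(\inf_{\mathcal U}q)\cosh(d_\infty-z_2)$. For small $\eta$, it follows that $-u_\infty'\circ\Xi\ge C^{-1}\cosh(d_\infty-z_2)$, where $\Xi$ is the limiting flattening map. This gives the last assertion. ∎

### Fixing $\eta$, $h$ and $\lambda$

Choose $\eta$, then $h<1/4$, then $\lambda$, so that Proposition 7 applies and the following hold for all $t\in\mathcal T$ and $\|w\|\le\eta$:

* **(a)** $\Xi_w(S)/\lambda$ is $\varepsilon$-close to $\Sigma$;
* **(b)** $\|U_{\mu_t}-U\|_{C^3(\mathcal C)}\le\eta'/2$;
* **(c)** $\big|\mathsf F[U_{\mu_t}+w]/\Lambda-\mathcal F(t)\big|\le r_0/2$;
* **(d)** $Cg/\lambda<1$, with $C$ from the last assertion of Proposition 7.

The distance in (a) is at most $C\eta+o(1)$, and (b) follows from (4.3).

For (c), note that $\Phi_t$ has $C^1$ norm at most $C_he^{\lambda\rho}$ on the circles $\partial B_4(p_j^*)$. By (4.2), replacing $\Phi_t$ with $U_{\mu_t}+w$ changes $\mathsf F$ by at most $C_he^{\lambda\rho}$. This is negligible compared with $\Lambda\ge c_h\lambda^{-1/2}e^{\lambda(2\rho-h)}$, so (c) follows from Lemma 5.

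From now on, constants may depend on these choices but not on $\tau$.

## 6. Analytic cores with one vorticity function

Put

$$\langle\zeta\rangle=(1+|\zeta|^2)^{1/2},\qquad V=\log\big(8\langle\zeta\rangle^{-4}\big),\qquad\Gamma\varphi=-\frac1{2\pi}\log|\cdot|*\varphi .$$

Then $\int e^V=8\pi$ and $\Gamma e^V=V-\log8$.

Fix $\kappa\in(0,1)$ with $\kappa<(a_j/a_k)^2$ for all $j,k$ and $t\in\mathcal T$. Let $\mathcal Y$ be the space of continuous functions on $\mathbb R^2$ with finite norm $\|\varphi\|=\sup\langle\zeta\rangle^{2+\kappa}|\varphi|$. For $\varphi\in\mathcal Y$,

$$|\Gamma\varphi|\le C\|\varphi\|\log(2+|\zeta|),\qquad|\nabla\Gamma\varphi|\le C\|\varphi\|,\tag{6.1}$$

and $\Gamma\varphi+\frac1{2\pi}(\int\varphi)\log|\zeta|\to0$ at infinity.

Fix a smooth radial bump $\theta\ge0$, not identically zero and supported in the unit disc. Put $Z=\theta\nabla V$.

**Lemma 8.** *The map $(\varphi,\beta)\mapsto\varphi-e^V\Gamma\varphi-\beta\cdot Z$ from $\mathcal Y\times\mathbb R^2$ to $\mathcal Y$ has a bounded linear right inverse.*

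*Proof.* By (6.1), $e^V\Gamma$ is compact on $\mathcal Y$. So $I-e^V\Gamma$ is Fredholm of index zero.

If $\varphi$ is in its kernel, then $\phi=\Gamma\varphi$ solves $\Delta\phi+e^V\phi=0$. The angular mean of $\phi$ is a regular radial solution, hence a multiple of the bounded function $(1-|\zeta|^2)/(1+|\zeta|^2)$. Thus $\int\varphi=0$, and $\phi\to0$ at infinity.

Stereographic projection turns the equation into $\Delta_{S^2}\phi+2\phi=0$, with a removable singularity at the pole. So $\phi$ is a first spherical harmonic vanishing at the pole. That is, $\phi\in\operatorname{span}(\partial_1V,\partial_2V)$. The range therefore has codimension at most two.

Since $\Gamma(e^V\partial_iV)=\partial_iV$, the range is annihilated by $\partial_1V$ and $\partial_2V$. The matrix $\int Z\otimes\nabla V$ is positive definite, so the components of $Z$ span a complement of the range. The map in the lemma is thus onto with finite-dimensional kernel. ∎

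Let $\mathcal M:\mathcal Y\to\mathcal Y$ be the first component of this right inverse.

### 6.1 The ansatz

The unknowns $(v,b,\varphi)\in W\times\mathbb R^N\times\mathcal Y^N$ range over the closed, bounded, convex set

$$\mathcal K=\{|v|\le r_0,\quad|b_j|\le M_0,\quad\|\varphi_j\|\le\tau^{-2}\},$$

where $M_0$ is chosen below. Take $p_j$ and $a_j$ at $t=t(v)$, and define

$$\ell_j=e^{-\tau/a_j^2},\qquad\zeta_j=\frac{z-p_j}{\ell_j},\qquad\mu_j(z)=\frac{a_j}{4\ell_j^2}(e^V+\varphi_j)(\zeta_j),$$

$$\mu=\sum_j\mathbf 1_{B_3(p_j^*)}\mu_j,\qquad f(s)=\sum_{k=1}^N2a_k\ell_k^2e^{-b_k}e^{4s/a_k}.\tag{6.2}$$

This choice of the core sizes $\ell_j$ will make the $k$th exponential negligible in every core except the $k$th.

As $\tau\to\infty$, uniformly on $\mathcal K$,

$$\int|\mu_j|\le C,\qquad\int\mu_j\to2\pi a_j,\qquad|\mu_j(z)|\le C\ell_j^\kappa|z-p_j|^{-2-\kappa}.$$

Hence $U_\mu-U_{\mu_t}\to0$ in $C^3(\mathcal C)$, and in $C^1$ outside the discs $B_{1/2}(p_j^*)$. Also $f\to0$ in $C^2_{\rm loc}$. By (b), Proposition 7 applies for large $\tau$ and produces $w$ and $u$.

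Define $H_j$ on $B_2(p_j^*)$ by

$$\frac{4u}{a_j}=V(\zeta_j)+\Gamma\varphi_j(\zeta_j)-\log(8\ell_j^4)+H_j(z).\tag{6.3}$$

A change of variables in $\Gamma\mu_j$ gives

$$H_j=\frac4{a_j}(U_\mu-\Gamma\mu_j+w)+\frac{\log(1/\ell_j)}{2\pi}\int\varphi_j .$$

The last term is $O(1/\tau)$. The function $U_\mu-\Gamma\mu_j$ is bounded in $C^1(B_2(p_j^*))$. Indeed, $K_0(|z|)+\log|z|$ is $C^1$, the mass of $|\mu_j|$ is bounded, and the other sources and the tail of $\mu_j$ lie outside $B_3(p_j^*)$.

Since $U_\mu$ does not involve $b$ and $\|w\|\le\eta$, the resulting bound on $H_j$ is independent of $M_0$ and $\tau$. We can therefore choose $M_0$ so that

$$\|H_j\|_{C^1(B_2(p_j^*))}\le M_0.\tag{6.4}$$

### 6.2 The core equations

We want, for some $\beta_j\in\mathbb R^2$,

$$\mu_j=\chi_jf(u)+\frac{a_j}{4\ell_j^2}\,\beta_j\cdot Z(\zeta_j).\tag{6.5}$$

Regard all functions as functions of $\zeta=\zeta_j$. If $b_j=H_j(p_j)$, then by (6.3) equation (6.5) is equivalent to

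$$\varphi_j-e^V\Gamma\varphi_j-\beta_j\cdot Z=\mathcal R_j,$$

where

$$\mathcal R_j=e^V\Big(\chi_je^{\Gamma\varphi_j+H_j-H_j(p_j)}-1-\Gamma\varphi_j\Big)+\sum_{k\ne j}E_{jk},\qquad E_{jk}=8\frac{a_k}{a_j}\ell_j^2\ell_k^2e^{-b_k}\chi_je^{4u/a_k}.$$

We use this formula to define $\mathcal R_j$ on all of $\mathcal K$, and claim that

$$\|\mathcal R_j\|\le C\tau^{-4}.\tag{6.6}$$

On $\operatorname{supp}\chi_j$ we have $|\zeta|\le3/\ell_j$. So (6.1) and (6.4) give

$$|\Gamma\varphi_j|\le C/\tau,\qquad|H_j-H_j(p_j)|\le C\ell_j|\zeta| .$$

Where $\chi_j\ne1$, we have $\ell_j|\zeta|\ge\frac12$. The bracket in $\mathcal R_j$ is therefore bounded everywhere by $C(|\Gamma\varphi_j|^2+\ell_j|\zeta|)$. Since $\kappa<1$, its product with $e^V$ has norm at most $C(\tau^{-4}+\ell_j)$.

For $E_{jk}$, put $\vartheta=a_j/a_k$. This ratio stays away from $1$ on $\mathcal T$, because the $\alpha_j$ are distinct. We have $\ell_k=\ell_j^{\vartheta^2}$. By (6.3), $e^{4u/a_j}$ is comparable to $(\ell_j\langle\zeta\rangle)^{-4}$ on $\operatorname{supp}\chi_j$. There $1\le\langle\zeta\rangle\le4/\ell_j$, so

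$$\langle\zeta\rangle^{2+\kappa}|E_{jk}|\le C\ell_j^{2(\vartheta-1)^2}\langle\zeta\rangle^{2+\kappa-4\vartheta}\le C\Big(\ell_j^{2(\vartheta-1)^2}+\ell_j^{2\vartheta^2-\kappa}\Big).$$

Both exponents are positive, so this is exponentially small in $\tau$. This proves (6.6).

### 6.3 The fixed point

Let $G(s)=\int_0^sf$, and define

$$\mathsf T=\nabla u\otimes\nabla u-\Big(\tfrac12|\nabla u|^2+\tfrac12u^2-G(u)\Big)I,\qquad\widehat{\mathsf F}_j=-\oint_{\partial B_4(p_j^*)}\mathsf Tn .$$

On these circles, $G(u)\to0$ and $U_\mu-U_{\mu_t}\to0$ in $C^1$. By (c) and (3.1), for large $\tau$,

$$|\widehat{\mathsf F}/\Lambda-v|\le r_0.\tag{6.7}$$

Let $\Pi$ be the orthogonal projection onto $W$. Consider the map

$$(v,b,\varphi)\longmapsto\Big(v-\Pi\widehat{\mathsf F}/\Lambda,\ \ (H_j(p_j))_j,\ \ (\mathcal M\mathcal R_j)_j\Big).$$

By (6.7), (6.4) and (6.6), it sends $\mathcal K$ into itself for large $\tau$.

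For fixed $\tau$, the pair $(\mu,f)$ depends continuously on the unknowns. So the map is continuous by Proposition 7. The functions $\mathcal R_j$ are locally equi-Lipschitz and bounded by $C_\tau\langle\zeta\rangle^{-3}$. They therefore form a precompact subset of $\mathcal Y$, and the map is compact.

Schauder's theorem gives a fixed point. There (6.5) holds and $\Pi\widehat{\mathsf F}=0$. By (6.5), $\mu_j$ is supported in $B_2(p_j^*)$, so the truncation in (6.2) has no effect. Thus (5.3) reads

$$(1-\Delta)u=f(u)+\sum_jm_j,\qquad m_j=\frac{a_j}{4\ell_j^2}\,\beta_j\cdot Z(\zeta_j).\tag{6.8}$$

In particular, $u$ is smooth in the interior, and

$$\operatorname{div}\mathsf T=-\sum_jm_j\nabla u.\tag{6.9}$$

### 6.4 The multipliers vanish

Integrate the horizontal component of (6.9) over the fluid outside the discs $B_4(p_j^*)$. Use one period in case (P). In case (S), use $|z_1|<R$ and let $R\to\infty$. The outer boundary contributes nothing:

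* On the bed, $\mathbf e_1\cdot\mathsf Tn=0$ because $u$ is constant.
* On the surface, $\mathsf Tn=\frac12q_\lambda^2n$. The contribution is $\pm\frac12\int q_\lambda^2\,dz_2$. It vanishes because $q_\lambda$ depends only on $z_2$ and the two ends have the same height.
* The lateral contributions cancel, by periodicity or by convergence to the same shear flow.

Hence $\sum_j\widehat{\mathsf F}_j\cdot\mathbf e_1=0$, which means $\widehat{\mathsf F}\in W$. Since $\Pi\widehat{\mathsf F}=0$, we conclude that $\widehat{\mathsf F}=0$.

On the other hand, (6.9) and (6.3) give

$$\widehat{\mathsf F}_j=\int m_j\nabla u\,dz=\frac{a_j^2}{16\ell_j}\int(\beta_j\cdot Z)\big(\nabla V+\nabla\Gamma\varphi_j+\ell_j\nabla_zH_j\big)\,d\zeta.\tag{6.10}$$

The last two terms in the bracket tend to zero uniformly as $\tau\to\infty$, and $\int Z\otimes\nabla V$ is positive definite. Therefore every $\beta_j=0$, and $u$ solves (2.1).

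### 6.5 Proof of Theorem 1

Put $\psi(P)=\lambda^{-1}u(\lambda P)$. It solves (1.1) with $\gamma$ of the form (1.2). Its surface is $\varepsilon$-close to $\Sigma$ by (a). Periodicity in case (P) holds by construction. In case (S), the assertions about the limiting flow follow from Proposition 7 and (d).

It remains to prove analyticity. In the interior it follows from elliptic regularity, since $\gamma$ is entire. At the surface we use the theorem of Kinderlehrer and Nirenberg [KN]:

> Suppose that $\psi$ is $C^2$ up to a $C^1$ boundary and solves an analytic elliptic equation. Suppose that on the boundary $\psi=0$, $\nabla\psi\ne0$ and $B(P,\nabla\psi)=0$, where $B(P,p)$ is analytic and $\nabla_pB\cdot n\ne0$. Then the boundary is analytic.

Here $\psi$ and the surface are $C^{2,1/2}$, and $B=|p|^2+2gy-Q$. Moreover $|\nabla_pB\cdot n|=2q>0$. So the theorem applies. ∎

## 7. Proof of Theorem 3

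Take $g=0$, $Q=1$ and $\Sigma=\partial\Omega_0$. Let

$$\sigma=\{P\in\Omega_0:\operatorname{dist}(P,\Sigma)\ge\rho\}.$$

For small $\rho$, this set is compact and connected. Select all hubs whose hexagons meet $\sigma$, and use full wheels only. Omit the anchors, the bed, the images and the term $Ae^{-z_2}$. Replace $W$ by

$$W=\Big\{F:\ \sum_jF_j=0,\quad\sum_jP_j\times F_j=0\Big\}.$$

This is the orthogonal complement of the infinitesimal rigid motions, so Step 1 of Proposition 4 applies. Steps 2 and 3 are unchanged. In Step 4 there is no anchor condition, and we choose the origin so that all $w_j$ lie in the upper half-plane.

Sections 4, 5 and 6.1–6.3 apply with $D$ the bounded domain enclosed by $S$. In Lemma 6, the point $P-(\rho+r)\nu$ now always lies in $\sigma$. We obtain a solution of (6.8) with $u=0$ and $|\nabla u|=1$ on the boundary, and with $\widehat{\mathsf F}\in W^\perp$.

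On the boundary $\mathsf Tn=\frac12n$, which has zero total force and zero total torque. Since $\mathsf T$ is symmetric, (6.9) gives

$$\sum_j\widehat{\mathsf F}_j=0,\qquad\sum_j\int m_j\,z\times\nabla u\,dz=0 .$$

On $\operatorname{supp}m_j$ we have $|z-\lambda P_j|\le C_h$. For large $\tau$, the computation (6.10) also gives $\int|m_j\nabla u|\le C|\widehat{\mathsf F}_j|$, with $C$ depending only on $\theta$. Consequently

$$\Big|\sum_jP_j\times\widehat{\mathsf F}_j\Big|\le C_h\lambda^{-1}|\widehat{\mathsf F}| .$$

On $W^\perp$, the quantity $|\sum_jF_j|+|\sum_jP_j\times F_j|$ is a norm independent of $\lambda$. If $\lambda$ was chosen large enough in terms of $h$, it follows that $\widehat{\mathsf F}=0$. Then every $\beta_j=0$ by (6.10).

Rescaling and analyticity are as in Section 6.5. By (4.3), the normal derivative is $-1$ on every boundary component. The solution is positive near the boundary and, by (6.3), negative at the cores of the hubs. ∎

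## References

[AMPW] W. Ao, M. Musso, F. Pacard, J. Wei, *Solutions without any symmetry for semilinear elliptic problems*, arXiv:1401.0271.

[BP] S. Baraket, F. Pacard, *Construction of singular limits for a semilinear elliptic equation in dimension 2*, Calc. Var. PDE 6 (1998).

[CGT] R. Connelly, S. Gortler, L. Theran, *Rigidity for sticky discs*, Proc. R. Soc. A 475 (2019).

[CH] M. Cadiot, S. Haziot, *Global bifurcation and the constructive existence of overhanging periodic steady water waves*, arXiv:2607.13567.

[CS] W. Craig, P. Sternberg, *Symmetry of solitary waves*, Comm. PDE 13 (1988).

[CVWW] R. M. Chen, K. Varholm, S. Walsh, M. H. Wheeler, *Vortex-carrying solitary gravity waves of large amplitude*, arXiv:2404.08074.

[DDMW] J. Dávila, M. del Pino, M. Musso, M. H. Wheeler, *Overhanging solitary water waves*, arXiv:2409.01182.

[DKM] M. del Pino, M. Kowalczyk, M. Musso, *Singular limits in Liouville-type equations*, Calc. Var. PDE 24 (2005).

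[EWZ] M. Ehrnström, S. Walsh, C. Zeng, *Smooth stationary water waves with exponentially localized vorticity*, J. Eur. Math. Soc. 25 (2023).

[FWZ] Z. Fan, Y. Wang, Y. Zheng, *Smooth stationary water waves with multiple vortex spikes*, arXiv:2610.35129.

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer.

[H] V. M. Hur, *Symmetry of solitary water waves with vorticity*, Math. Res. Lett. 15 (2008).

[HaW] S. Haziot, M. H. Wheeler, *Large-amplitude steady solitary water waves with constant vorticity*, Arch. Ration. Mech. Anal. 247 (2023).

[HLTZ] T.-Y. Hsiao, Z. Liang, G. To, Y. Zhang, *Existence of pure capillary solitary waves in constant vorticity flows*, arXiv:2602.01431.

[HuW] V. M. Hur, M. H. Wheeler, *Overhanging and touching waves in constant vorticity flows*, arXiv:2107.14014.

[KKL] V. Kozlov, N. Kuznetsov, E. Lokharu, *Solitary waves on constant vorticity flows with an interior stagnation point*, J. Fluid Mech. 904 (2020).

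[KL] V. Kozlov, E. Lokharu, *Small-amplitude steady water waves with critical layers: non-symmetric waves*, J. Differential Equations 267 (2019).

[KLW] V. Kozlov, E. Lokharu, M. H. Wheeler, *Nonexistence of subcritical solitary waves*, arXiv:2001.10447.

[KN] D. Kinderlehrer, L. Nirenberg, *Regularity in free boundary problems*, Ann. Scuola Norm. Sup. Pisa (4) 4 (1977).

[R] D. Ruiz, *Nonsymmetric sign-changing solutions to overdetermined elliptic problems in bounded domains*, J. Eur. Math. Soc.

[S] J. Serrin, *A symmetry problem in potential theory*, Arch. Ration. Mech. Anal. 43 (1971).

[WYZ] Y. Wang, S. Yan, M. Zhou, *Asymmetric periodic water waves in finite depth*, arXiv:2609.08150.
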